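\documentclass[11pt, oneside]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.4in]{geometry}
\usepackage{hyperref}

\newtheorem{intro_thm}{Theorem}
\newtheorem{intro_cor}[intro_thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{es}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{oss}[lemma]{Remark}

\newcommand\calC{{\mathcal C}}
\newcommand\calD{{\mathcal D}}
\newcommand\calH{{\mathcal H}}
\newcommand\calK{{\mathcal K}}
\newcommand\calN{{\mathcal N}}
\newcommand\calU{{\mathcal U}}
\newcommand\matP{{\mathbb P}}
\newcommand\matE{{\mathbb E}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Boundary maps and measure equivalence]{Boundary maps and measure equivalence rigidity for hyperbolic groups with property (T)}
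\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an infinite hyperbolic group with property (T) and without non-trivial finite normal subgroups. From the slices of the boundary maps of its measure equivalence cocycles we build a locally compact group $G$ containing $\Gamma$ as a cocompact lattice. We prove that the countable groups measure equivalent to $\Gamma$ are exactly the lattices of $G$, up to finite kernel. No integrability is assumed.

It follows that a hyperbolic group which is measure equivalent to $\Gamma$ is quasi-isometric to it. If $\Gamma$ is a random group at density between $1/3$ and $1/2$, the same holds for every torsion-free group measure equivalent to $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Measure equivalence was proposed by Gromov \cite{Gro93} as a measurable counterpart of quasi-isometry. Its model example is a pair of lattices in the same locally compact group, and the rigidity problem asks for which groups this example accounts for the whole equivalence class. Furman \cite{Fur99} solved it for lattices in simple Lie groups of higher rank, using Zimmer's cocycle superrigidity \cite{Zim84}. Rigidity theorems were later proved for products of negatively curved groups \cite{MS06}, for mapping class groups \cite{Kid10} and for $\mathrm{Out}(F_N)$ \cite{GH21}.

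Much less is known for a single hyperbolic group. Free groups and surface groups lie in one very large class, so some hypothesis is needed, and property (T) is a natural one. Adams \cite{Ada94} showed that the orbit relations of hyperbolic groups are indecomposable. Some classes are distinguished by the Cowling--Haagerup constant \cite{CZ89} or by $\ell^2$-Betti numbers \cite{Gab02}. The geometric results closest to ours assume integrability. Bader, Furman and Sauer \cite{BFS13} described the $\mathrm{L}^1$-classes of lattices in $\mathrm{SO}(n,1)$, $n\geq 3$, and, by means of \cite{FH06}, the $\mathrm{L}^2$-classes of lattices in $\mathrm{Sp}(n,1)$ and $\mathrm{F}_{4(-20)}$. Preservation of hyperbolicity under quantitative hypotheses is studied in \cite{DKLMT}. To our knowledge, it was not known whether two measure equivalent hyperbolic groups with property (T) must be quasi-isometric, even for random groups. One difficulty is that such a group comes with no ambient group in which to look for its measure equivalence class.

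In this paper we construct the ambient group. Our starting point is the strategy of Sarti and Savini \cite{SS20} for cocycles into isometry groups of CAT(0)-spaces. Extending \cite{BDL16}, they obtain a boundary map from amenability and metric ergodicity. They then regard its slices as a measurable family of maps, and use this family to reduce a maximal cocycle with infinite dimensional target to a finite dimensional group. We apply this strategy to all the measure equivalence cocycles of $\Gamma$ at once. Couplings are defined in Section \ref{sec_couplings}.

\begin{intro_thm}\label{thm_taut}
Let $\Gamma$ be an infinite hyperbolic group with property \textup{(T)} and without non-trivial finite normal subgroups. There is a locally compact second countable group $G$, containing $\Gamma$ as a cocompact lattice, with the following property. Every $(\Gamma,\Gamma)$-coupling $\Sigma$ admits an essentially unique measurable map $\Phi:\Sigma\to G$ such that
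$$\Phi(\gamma\omega\eta)=\gamma\,\Phi(\omega)\,\eta$$
for all $\gamma,\eta\in\Gamma$ and almost every $\omega\in\Sigma$.
\end{intro_thm}

In the language of \cite{BFS13}, the group $\Gamma$ is \emph{taut relative to} $G$. Every hyperbolic group has a maximal finite normal subgroup, and in general we denote by $G$ the group attached to the corresponding quotient. Two groups are \emph{virtually isomorphic} if they become isomorphic after passing to finite index subgroups and dividing by finite normal subgroups.

\begin{intro_thm}\label{thm_rigidity}
Let $\Gamma$ be an infinite hyperbolic group with property \textup{(T)}. A countable group $\Lambda$ is measure equivalent to $\Gamma$ if and only if there is a homomorphism $\Lambda\to G$ with finite kernel whose image is a lattice. In this case the following hold.
\begin{itemize}
\item[(i)] If $\Lambda$ is hyperbolic, then the lattice is cocompact and $\Lambda$ is quasi-isometric to $\Gamma$.
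\item[(ii)] Suppose that $\Gamma$ is not virtually isomorphic to a lattice in $\mathrm{Sp}(n,1)$ or $\mathrm{F}_{4(-20)}$, and that the finite subgroups of $\Lambda$ have bounded order. Then $\Gamma$ and $\Lambda$ act properly and cocompactly on the same connected locally finite graph. In particular $\Lambda$ is hyperbolic and quasi-isometric to $\Gamma$.
\item[(iii)] If the quasi-isometry group of $\Gamma$ is countable, then $\Lambda$ is virtually isomorphic to $\Gamma$.
\end{itemize}
\end{intro_thm}

Thus, among hyperbolic groups with property (T), the topology of the boundary and its conformal dimension are invariants of measure equivalence. We illustrate this with random groups. Their $\ell^2$-Betti numbers are concentrated in degree two in the range below, so Gaboriau's theorem does not distinguish them.

\begin{intro_cor}\label{cor_random}
Let $\Gamma$ be a random group in the triangular model at density $d\in(1/3,1/2)$. With probability tending to one, every torsion-free countable group measure equivalent to $\Gamma$ is hyperbolic and quasi-isometric to $\Gamma$. Moreover, for any fixed countable group $\Lambda$, the probability that $\Gamma$ is measure equivalent to $\Lambda$ tends to zero.
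\end{intro_cor}

The proof of Theorem \ref{thm_taut} has two parts. The slices of the boundary maps send each coupling to a fixed Polish space $\calN$, so that each coupling determines a measure on $\calN$. Let $\calC$ be the set of these measures, suitably normalized. The first part is the following statement.

\begin{intro_thm}\label{thm_compact}
Let $\Gamma$ be as in Theorem \ref{thm_taut}. Then $\calC$ is compact, and every $(\Gamma,\Gamma)$-coupling has index one.
\end{intro_thm}

This is a measurable analogue of the finiteness of $\mathrm{Out}(\Gamma)$ due to Paulin \cite{Pau91}, and we use his rescaling argument. For couplings coming from isomorphisms between finite index subgroups, the assertion on the index is a special case of a theorem of Lazarovich \cite{Laz23}.

In the second part, composition of couplings makes $\calC$ a compact convex semigroup. We show that it has an absorbing element $\nu$, and that almost every slice acts on $(\calN,\nu)$ preserving the measure. This maps every coupling to the unitary group of $\mathrm{L}^2(\calN,\nu)$. Finally we prove that all these maps take values in one locally compact subgroup, whose Haar measure is the image of $\nu$. The model for this part is the classical description of idempotent measures as Haar measures, which goes back to Kawada and It\^o \cite{KI40}.

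\medskip
\paragraph{\textbf{Plan of the paper.}} Section \ref{sec_compact} deals with compactness. We collect the facts we need on hyperbolic groups and property (T) (Section \ref{sec_groups}) and on couplings (Section \ref{sec_couplings}), and we define the space of slices (Section \ref{sec_slices}). We then bound the distortion of couplings (Section \ref{sec_tight}) and prove Theorem \ref{thm_compact} (Section \ref{sec_proof_compact}).

In Section \ref{sec_reduction} we multiply slices (Section \ref{sec_product}) and find the absorbing measure (Section \ref{sec_absorbing}). After recalling the structure of lattice envelopes (Section \ref{sec_envelopes}), we prove Theorem \ref{thm_taut} (Section \ref{sec_proof_taut}). Theorem \ref{thm_rigidity} and Corollary \ref{cor_random} are deduced in Section \ref{sec_consequences}.

\section{Boundary maps and compactness of the space of couplings}\label{sec_compact}

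The goal of this section is Theorem \ref{thm_compact}. Until the end of Section \ref{sec_reduction}, the group $\Gamma$ is as in Theorem \ref{thm_taut}. We fix a finite symmetric generating set $S$ containing the identity $e$, with left invariant word metric $d_S$, and we write $\overline\Gamma=\Gamma\cup\partial\Gamma$.

\subsection{Hyperbolic groups and property (T)}\label{sec_groups}

The group $\Gamma$ is non-elementary, and all its non-trivial conjugacy classes are infinite. We use the following standard facts (see \cite{BH99,Bow99} for background).

\begin{itemize}
\item[(H1)] Every sequence of distinct elements of $\Gamma$ has a subsequence converging to a constant $\xi^+$ locally uniformly on $\partial\Gamma\setminus\{\xi^-\}$, for some $\xi^\pm\in\partial\Gamma$. The action on triples of distinct boundary points is proper.
\item[(H2)] Given $p\in\Prob(\partial\Gamma)$ and a non-empty open set $U\subset\partial\Gamma$, there is $\gamma\in\Gamma$ with $(\gamma p)(U)>9/10$. In particular $\partial\Gamma$ carries no invariant probability measure.
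\item[(H3)] If $U_1,U_2,U_3\subset\overline\Gamma$ have pairwise disjoint closures, there is $C$ such that, for any $z_1,z_2,z_3\in\Gamma$, at most $C$ elements $x\in\Gamma$ satisfy $z_i\in xU_i$ for all $i$. Indeed such an $x$ is uniformly close to a center of the triangle $z_1z_2z_3$.
\item[(H4)] There is $\delta$ with the following property. If $v$ and $v'$ are vertices nearest to the midpoints of geodesics $[z_1,z_2]$ and $[z_1',z_2']$, then
$$d_S(v,v')\leq\max_{i,l}d_S(z_i,z_l')-\tfrac12 d_S(z_1,z_2)-\tfrac12 d_S(z'_1,z'_2)+\delta .$$
This follows by applying the four point condition twice.
\end{itemize}

Property (T) will be used in three forms \cite{BHV08,GW97}.

\begin{itemize}
\item[(T1)] There is $\kappa\geq1$ such that $\|\xi-\xi_\infty\|^2\leq\kappa\max_{s\in S}\|s\xi-\xi\|^2$ for every vector $\xi$ of a unitary representation, where $\xi_\infty$ is the projection of $\xi$ on the invariant vectors.
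\item[(T2)] On a compact metrizable $\Gamma$-space, a weak limit of ergodic invariant probability measures is ergodic.
\item[(T3)] Given $c,\varepsilon>0$, there is a finite set $F\subset\Gamma$ such that, in every ergodic probability measure preserving action, $F^{-1}A$ has measure at least $1-\varepsilon$ whenever $A$ has measure at least $c$. This follows from the uniform spectral gap of the random walk defined by $S$.
\end{itemize}

\subsection{Couplings and sections}\label{sec_couplings}

\begin{defn}
Let $\Lambda$ be a countable group. A \emph{$(\Gamma,\Lambda)$-coupling} is a standard Borel space $\Sigma$ with a non-zero $\sigma$-finite measure $m$ and commuting measure preserving actions, of $\Gamma$ on the left and of $\Lambda$ on the right. Each action is required to be essentially free and to admit a fundamental domain of finite measure. If a coupling exists, the two groups are \emph{measure equivalent}.

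If $X$ and $Y$ are fundamental domains for the right and the left action respectively, the \emph{index} is $\ind(\Sigma)\coloneqq m(Y)/m(X)$. The coupling is \emph{normalized} if $m(X)=1$.
\end{defn}

Unless otherwise stated, a coupling is a $(\Gamma,\Gamma)$-coupling, and an \emph{equivariant} map is a measurable map which is almost everywhere equivariant for both actions. We regard right invariant functions on $\Sigma$ as random variables on $\Sigma/\Gamma$. We write $\matP$ and $\matE$ for the normalized measure on this space and its integral. The left action preserves $\matP$, and $\Sigma$ is \emph{ergodic} if $\matP$ is ergodic.

\begin{es}\label{ex_couplings}
We need three constructions.
\begin{itemize}
\item[(i)] A locally compact second countable group containing $\Gamma$ as a lattice is a coupling, with its Haar measure.
\item[(ii)] The \emph{opposite} $\check E$ of a space $E$ with two commuting actions is the same space with $\gamma\cdot a\cdot\eta\coloneqq\eta^{-1}a\gamma^{-1}$. The opposite of a coupling is a coupling with the inverse index.
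\item[(iii)] The \emph{composition} $\Sigma\times_\Gamma\Sigma'$ is the quotient of $\Sigma\times\Sigma'$ by the action $(\omega,\omega')\mapsto(\omega\theta^{-1},\theta\omega')$. It has fundamental domains $X\times X'$ and $Y\times Y'$, so the index is multiplicative.
\end{itemize}
\end{es}

\begin{defn}
A \emph{section} of a coupling $\Sigma$ is a measurable family of maps $f_\omega:\Gamma\to\Gamma$, for $\omega\in\Sigma$, such that
$$f_{\gamma\omega\eta}(x)=\eta^{-1}f_\omega(\gamma^{-1}x).$$
\end{defn}

Sections correspond to fundamental domains of the right action. We set $X=\{\omega\,|\,f_\omega(e)=e\}$, and conversely $f_\omega(x)$ is determined by $x^{-1}\omega f_\omega(x)\in X$. The usual measure equivalence cocycle is $\sigma(\gamma,\omega)=f_\omega(\gamma^{-1})^{-1}$, for $\omega\in X$. To define a new section $f'$ it suffices to prescribe $f'_\omega(e)$ for $\omega\in X$. A section $g$ of $\check\Sigma$ satisfies $g_{\gamma\omega\eta}(y)=\gamma g_\omega(\eta y)$.

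We denote by $F_\omega(x)\coloneqq f_\omega^{-1}(f_\omega(x))$ the fiber through $x$. For $\omega\in X$ we have
\begin{equation}\label{eq_fiber}
|F_\omega(e)|=|\Gamma\omega\cap X| .
\end{equation}
Since $\int_Y|\Gamma\omega\cap X|\,dm=m(X)<\infty$, all fibers are finite almost surely.

\subsection{Boundary maps and their slices}\label{sec_slices}

Let $B$ be the Poisson boundary of the simple random walk defined by $S$, with its harmonic measure $db$. The action on $B$ is amenable \cite{Zim84}. Moreover, every measurable $\Gamma$-equivariant map from $B\times B$ to a separable unitary representation is essentially constant \cite{Kai03,BF14}. We call this property \emph{double ergodicity}.

Consider the compact metrizable space of harmonic maps
$$\calH\coloneqq\Big\{u:\Gamma\to\Prob(\partial\Gamma)\;\Big|\;u(x)=\frac1{|S|}\sum_{s\in S}u(xs)\Big\},$$
with the actions $(\gamma u\eta)(x)=\eta^{-1}u(\gamma^{-1}x)$. The Poisson formula $u(x)=\int_B\phi(xb)\,db$ identifies $\calH$ with the space of classes of measurable maps $\phi:B\to\Prob(\partial\Gamma)$. Hence an equivariant map $\Sigma\to\calH$ is the family of slices of a $\sigma$-equivariant map $B\times X\to\Prob(\partial\Gamma)$.

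The right action is proper on the open set of those $u$ for which $u(e)$ has no atom of mass at least $1/2$. Indeed, suppose that $p_j\to p$, that $p$ has no such atom, and that $(\eta_j)$ converges as in (H1). Then every limit of $\eta_jp_j$ gives mass more than $1/2$ to $\xi^+$.

Let $\calH^*$ be the set of those $u\in\calH$ for which $u(e)$ has no atoms and the right stabilizer is trivial. It is a $G_\delta$ set. It is invariant under both actions, because the measures $u(x)$ are mutually equivalent. We define
$$\calN\coloneqq\calH^*\times\check\calH^*\ \subset\ \calK\coloneqq\calH\times\check\calH .$$
By the previous paragraph both actions on $\calN$ are free, and the projections $\calN\to\calN/\Gamma$ and $\calN\to\Gamma\backslash\calN$ are coverings of Polish spaces.

The next statement is a form of the known existence and uniqueness of boundary maps for hyperbolic targets \cite{Ada96,MS04,BF14}. It plays the role of \cite[Proposition 2]{SS20}. We include a proof, in which, as in \cite{SS20}, ergodicity is applied with coefficients in a space of functions of the parameter $\omega$.

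\begin{prop}\label{prop_boundary}
Every coupling $\Sigma$ admits an essentially unique equivariant map $\beta_\Sigma:\Sigma\to\calK$. It takes values in $\calN$ almost everywhere.
\end{prop}

\begin{proof}
It is enough to treat $\calH$ and $\calH^*$, and then to apply the result to $\check\Sigma$. Existence follows from the amenability of $B\times X$.

Let $\omega\mapsto u_\omega$ be any equivariant map, with slices $\phi_\omega:B\to\Prob(\partial\Gamma)$. The support of $u_\omega(e)$ is left invariant and right equivariant in $\omega$. If it had at most two points on a set of positive measure, integrating its counting measure over the corresponding subset of $\Gamma\backslash\Sigma$ would give a finite invariant measure on $\partial\Gamma$. By (H2), the support therefore has at least three points almost surely.

By (H1) there is a Borel function $\chi\geq0$ on $(\partial\Gamma)^3$, vanishing off the distinct triples, such that $\sum_\eta\chi(\eta t)=1$ for every distinct triple $t$. Set
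$$w(b,b')(\omega)\coloneqq\int\chi\;d\big(\phi_\omega(b)+\phi_\omega(b')\big)^{\otimes3}.$$
We have $\sum_\eta w(b,b')(\omega\eta)\leq8$, so $w$ maps $B\times B$ to $\mathrm{L}^2(\Sigma)$, equivariantly for the left action. This representation has no non-zero invariant vector, hence $w=0$ by double ergodicity. Thus $\phi_\omega(b)+\phi_\omega(b')$ is almost surely supported on at most two points.

If $\phi_\omega(b)$ were not a Dirac mass for a positive measure set of $b$, then almost all the $\phi_\omega(b')$ would be supported on one pair of points. So would $u_\omega(e)$, and we have excluded this. Hence $\phi_\omega(b)$ is a Dirac mass almost surely. Applying this to the average of two equivariant maps proves uniqueness.

The indicator function of $\{\phi_\omega(b)=\phi_\omega(b')\}$ defines a $\Gamma$-equivariant map $B\times B\to\mathrm{L}^2(\Sigma/\Gamma)$, so it does not depend on $(b,b')$. Since $\phi_\omega$ is not constant, it vanishes. This means that $u_\omega(e)$ has no atoms.

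Finally, the right stabilizer of $u_\omega$ is finite by properness. Its distribution over $\Gamma\backslash\Sigma$ is a finite conjugation invariant measure on the countable set of finite subgroups. As non-trivial conjugacy classes are infinite, this stabilizer is almost surely trivial.
\end{proof}

\begin{defn}
We denote by $\calC$ the convex set of measures $\mu$ on $\calN$ such that $(\calN,\mu)$ is a normalized coupling. We identify $\mu$ with the probability measure it induces on $\calN/\Gamma$, and we give $\calC$ the weak topology of $\Prob(\calN/\Gamma)$. The \emph{law} of a normalized coupling $(\Sigma,m)$ is the measure $(\beta_\Sigma)_*m$.
\end{defn}

Fundamental domains pull back to fundamental domains under $\beta_\Sigma$. Hence the law of $\Sigma$ belongs to $\calC$ and has the same index as $\Sigma$.

\subsection{Tight sections}\label{sec_tight}

In this subsection $(\Sigma_j,m_j)$ is a sequence of ergodic normalized couplings. A sequence of sections $f_j$ is \emph{tight} if the random variables $d_S(f_{j,\omega}(e),f_{j,\omega}(s))$ form a tight sequence for each $s\in S$. By invariance, the same then holds for $d_S(f_{j,\omega}(x),f_{j,\omega}(y))$, for any fixed $x,y\in\Gamma$. We often omit the indices $j$ and $\omega$.

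The first lemma combines the rescaling argument of \cite{Pau91} with a fixed point argument for a measurable field of trees, in the spirit of Adams and Spatzier \cite{AS90}. Infinite distances are allowed in the limit, and this is why no integrability is needed.

\begin{lemma}\label{lemma_tight}
After passing to a subsequence, the couplings $\Sigma_j$ admit a tight sequence of sections.
\end{lemma}

\begin{proof}
Put $\varepsilon_0=1/(100\kappa)$. Let $L_j$ be the least positive integer for which some section $f_j$ satisfies
$$\matP\Big(\max_{s\in S}d_S(f_j(e),f_j(s))>L_j\Big)\leq\varepsilon_0 ,$$
and fix such a section. We may assume that $L_j$ is either constant or tends to infinity. Let $P_j$ be the distribution of the random pseudometric $d_S(f_j(x),f_j(y))/L_j$ in the compact $\Gamma$-space $\calD=[0,\infty]^{\Gamma\times\Gamma}$. We may also assume that $P_j$ converges weakly to a measure $P$.

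By (T2) the measure $P$ is ergodic. It is carried by pseudometrics $d$ with values in $[0,\infty]$, and $P(\max_sd(e,s)>1)\leq\varepsilon_0$. If $L_j\to\infty$, each class of points at finite mutual distance is $0$-hyperbolic, so it maps isometrically to a real tree. Define
$$k_d(x,y)\coloneqq\begin{cases}\exp(-\varepsilon_0d(x,y))&\text{if }L_j\to\infty,\\ \mathbf 1_{\{d(x,y)<\infty\}}&\text{if $L_j$ is constant.}\end{cases}$$
Tree metrics are conditionally of negative type, so in both cases $k_d$ is positive definite.

Let $V_d$ be the Hilbert space spanned by unit vectors $\xi_x(d)$, for $x\in\Gamma$, with inner products $k_d(x,y)$. The direct integral of the spaces $V_d$ over $P$ carries a unitary representation with $\gamma\xi_x=\xi_{\gamma x}$. For $s\in S$ we have
$$\|\xi_e-\xi_s\|^2=2\int(1-k_d(e,s))\,dP\leq4\varepsilon_0 .$$
By (T1) there is an invariant vector $\xi_\infty$ with $\|\xi_e-\xi_\infty\|<1/4$. The set
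$$Z(d)\coloneqq\{x\in\Gamma\;|\;\|\xi_x(d)-\xi_\infty(d)\|<1/4\}$$
satisfies $Z(\gamma d)=\gamma Z(d)$. It is non-empty with positive probability, hence almost surely. Any $x,y\in Z(d)$ satisfy $k_d(x,y)>7/8$.

To return to the couplings we use the following observation. Given a Borel map $t$ from $\calD$ to a countable set, there are Borel maps $t_j$ such that the distribution of $(d,(t_j(\gamma^{-1}d))_{\gamma\in\Gamma})$ under $P_j$ converges to that of $(d,(t(\gamma^{-1}d))_{\gamma\in\Gamma})$ under $P$. If $t$ is continuous $P$-almost everywhere, take $t_j=t$. In general, approximate $t$ in $P$-measure by such maps and use a diagonal argument.

\emph{Case (i): $L_j\to\infty$.} Here $Z(d)$ has finite diameter. Choose measurably a pair $t(d)=(x_1,x_2)$ in $Z(d)$ with $d(x_1,x_2)>\diam Z(d)-1/10$. For $s\in S$, the pair $(x'_1,x'_2)=s\,t(s^{-1}d)$ has the same property. Hence, almost surely, all distances between these four points are finite and
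$$\max_{i,l}d(x_i,x_l')-\tfrac12d(x_1,x_2)-\tfrac12d(x'_1,x'_2)<\tfrac1{10}.$$
This is an open condition, so it holds for $t_j$ with $P_j$-probability tending to one.

Define a new section by letting $f_j'(e)$ be a vertex nearest to the midpoint of a geodesic between the $f_j$-images of the pair $t_j(d)$. Then $f'_j(s)$ is such a vertex for the pair $s\,t_j(s^{-1}d)$. By (H4),
$$\matP\Big(\max_{s\in S}d_S(f'_j(e),f'_j(s))>L_j/10+\delta\Big)\longrightarrow0 .$$
This contradicts the minimality of $L_j$.

\emph{Case (ii): $L_j$ is constant.} Choose measurably a point $t(d)\in Z(d)$ and put $f_j'(e)\coloneqq f_j(t_j(d))$. The variable $d_S(f'_j(e),f'_j(s))/L_j$ converges in distribution to $d(t(d),s\,t(s^{-1}d))$. This is almost surely finite, since both points lie in $Z(d)$. Hence the sequence $f_j'$ is tight.
\end{proof}

A tight sequence of sections could still collapse larger and larger sets. We exclude this by a counting version of the argument that an amenable relation selects at most two boundary points \cite{Ada94}.

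\begin{lemma}\label{lemma_fibers}
Let $f_j$ be a tight sequence of sections. After passing to a subsequence, there are $N,c>0$ such that $\matP(|F(e)|\leq N)\geq c$ for all $j$.
\end{lemma}

\begin{proof}
Otherwise $\matE(1/|F(e)|)\to0$. Let $p_j\in\Prob(\Gamma)$ be the distribution of a uniformly chosen point of the random fiber $F(e)$. A uniformly chosen point of $F(\gamma)$ then has distribution $\gamma p_j$. Each atom of $p_j$ has mass at most $\matE(1/|F(e)|)$, so along a subsequence $p_j$ converges in $\Prob(\overline\Gamma)$ to a measure carried by $\partial\Gamma$.

Choose open sets $U_1,U_2,U_3\subset\overline\Gamma$ which meet $\partial\Gamma$ and have pairwise disjoint closures. By (H2) there are $\gamma_1,\gamma_2,\gamma_3$ such that $(\gamma_ip_j)(U_i)>9/10$ for large $j$. By tightness there is $L$ such that, with probability at least $9/10$, the three points $f(\gamma_i)$ lie within distance $L$ of $f(e)$.

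Given $\omega$ and $x$, choose independent uniform points $z_i\in F_\omega(x\gamma_i)$. If the three points $f_\omega(x\gamma_i)$ lie within distance $L$ of $f_\omega(x)$, let $r(\omega,x)$ be the probability that $z_i\in xU_i$ for all $i$. Otherwise set $r(\omega,x)=0$. Then $r(\gamma\omega\eta,\gamma x)=r(\omega,x)$, and $\matE\,r(\omega,e)\geq6/10$ for large $j$.

Let $M$ be the cardinality of a ball of radius $L$. As $x$ varies in $F_\omega(e)$ with $r(\omega,x)\neq0$, the triple of fibers $(F_\omega(x\gamma_i))_i$ takes at most $M^3$ values. By (H3), each value contributes at most $C$ to $\sum_{x\in F_\omega(e)}r(\omega,x)$. The invariance of $\matP$ gives
$$\matE\,r(\omega,e)=\matE\Big(\frac1{|F_\omega(e)|}\sum_{x\in F_\omega(e)}r(\omega,x)\Big)\leq CM^3\,\matE\Big(\frac1{|F(e)|}\Big)\longrightarrow0,$$
a contradiction.
\end{proof}

We can now control both directions of a coupling on the same fundamental domain.

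\begin{prop}\label{prop_two_sided}
After passing to a subsequence, $\ind(\Sigma_j)$ is bounded away from $0$ and $\infty$, and there are sections $f_j$ of $\Sigma_j$ and $g_j$ of $\check\Sigma_j$ with the following property. For each $x\in\Gamma$, the $\Gamma$-valued random variables $f_{j,\omega}(x)$ and $g_{j,\omega}(x)$ on $X_j=\{\omega\,|\,f_{j,\omega}(e)=e\}$ form tight sequences.
\end{prop}

\begin{proof}
Apply Lemmas \ref{lemma_tight} and \ref{lemma_fibers} to $\Sigma_j$ and to the normalization of $\check\Sigma_j$. We obtain tight sequences $f_j$ and $g_j$, with fundamental domains $X_j$ and $Y_j$. Let $N,c$ be the constants for $f_j$, and call $x\in\Gamma$ \emph{thin} for $\omega$ if $|F_\omega(x)|\leq N$. By Equation \eqref{eq_fiber}, every left invariant measurable set $A\subset\Sigma_j$ satisfies
\begin{equation}\label{eq_thin}
m_j\{\omega\in A\cap X_j\;|\;e\text{ is thin}\}\leq N\,m_j(A\cap Y_j).
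\end{equation}
Taking $A=\Sigma_j$ gives $\ind(\Sigma_j)\geq c/N$. The same argument for $\check\Sigma_j$ bounds the index from above.

For $x,y\in\Gamma$ consider the right invariant function
$$D_y(\omega,x)\coloneqq d_S\big(g_\omega(f_\omega(x)),\,g_\omega(f_\omega(x)y)\big).$$
It satisfies $D_y(\gamma\omega,\gamma x)=D_y(\omega,x)$. Applying \eqref{eq_thin} to $A=\{d_S(g(e),g(y))>R\}$, we get
$$\matP\big(x\text{ is thin and }D_y(\omega,x)>R\big)\leq N\,m_j\{\omega\in Y_j\;|\;d_S(g(e),g(y))>R\}.$$
The right-hand side tends to zero as $R\to\infty$, uniformly in $j$.

Fix $\varepsilon>0$. By (T3) and the tightness of $f_j$, with probability at least $1-\varepsilon$ there is a thin $x$ such that both $x$ and $y'=f(x)^{-1}f(e)$ lie in a finite set independent of $j$. We then have $D_y(\omega,e)\leq D_{y'}(\omega,x)+D_{y'y}(\omega,x)$. Therefore $D_y(\omega,e)$ is tight for each $y$.

Put $h_\omega=g_\omega\circ f_\omega$. It satisfies $h_{\gamma\omega\eta}(x)=\gamma h_\omega(\gamma^{-1}x)$. Hence, if $h(e)$ has distribution $p_j$, then $h(\gamma)$ has distribution $\gamma p_j$. By the previous paragraph and the tightness of $f_j$, the variable $d_S(h(e),h(\gamma))$ is tight. Thus every limit distribution of $(h(e),h(\gamma))$ in $\overline\Gamma\times\overline\Gamma$ is carried by the union of $\Gamma\times\Gamma$ and the diagonal of $\partial\Gamma$. Consequently, the restriction to $\partial\Gamma$ of any limit of $p_j$ is invariant, and it vanishes by (H2). So $h(e)$ is tight.

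On $X_j$ we have $f(e)=e$, $g(e)=h(e)$ and $d_S(g(e),g(y))=D_y(\omega,e)$. The statement follows.
\end{proof}

\subsection{Proof of compactness}\label{sec_proof_compact}

\begin{proof}[Proof of Theorem \ref{thm_compact}]
Let $\mu_j$ be a sequence of ergodic elements of $\calC$, and apply Proposition \ref{prop_two_sided} to the couplings $(\calN,\mu_j)$. Give $E=\Gamma^\Gamma\times\Gamma^\Gamma\times\calK$ the actions for which the maps $a\mapsto(f_{j,a},g_{j,a},a)$ are equivariant, and let $m_j$ be the image of $\mu_j$. The sets $X_E=\{f(e)=e\}$ and $Y_E=\{g(e)=e\}$ are open and closed fundamental domains for the right and the left action.

The restrictions of $m_j$ to $X_E$ form a tight sequence of probability measures, so we may assume that they converge. Extend the limit to a right invariant measure $m$ on $E$. It is also left invariant, since the left action on $E/\Gamma\cong X_E$ is continuous. The function $z\mapsto|z\Gamma\cap Y_E|$ is lower semicontinuous, whence
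$$m(Y_E)=\int_{X_E}|z\Gamma\cap Y_E|\,dm(z)\leq\liminf_j\ind(\mu_j)<\infty .$$
Thus $(E,m)$ is a coupling. By Proposition \ref{prop_boundary}, its third coordinate lies in $\calN$ almost everywhere. The weak convergence therefore takes place in the subspace of $X_E$ defined by this condition. Projecting to $\calN/\Gamma$, we see that $\mu_j$ converges.

By Prokhorov's theorem, the ergodic elements of $\calC$ form a tight subset of $\Prob(\calN/\Gamma)$. By Proposition \ref{prop_two_sided}, their indices lie in an interval $[C_0^{-1},C_0]$. The ergodic components of an element of $\calC$ belong to $\calC$, and the index is the average of their indices. Hence both conclusions hold for the whole of $\calC$.

To see that $\calC$ is closed, choose a continuous $\chi:\calN\to[0,1]$ with $\sum_\gamma\chi(\gamma a)=1$. For an invariant probability measure $\mu$ on $\calN/\Gamma$, a left fundamental domain in $\calN$ has measure $\int_{\calN/\Gamma}\sum_\eta\chi(a\eta)\,d\mu(a)$. This is lower semicontinuous in $\mu$, so it is at most $C_0$ on the closure of $\calC$. Hence $\calC$ is compact.

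Finally, the $n$-fold composition of a coupling $\Sigma$ with itself has index $\ind(\Sigma)^n$. This lies in $[C_0^{-1},C_0]$ for all $n$, so $\ind(\Sigma)=1$.
\end{proof}

\section{Reduction to a locally compact group}\label{sec_reduction}

We now construct the group $G$. A slice is defined only almost everywhere, and its image measure may be singular with respect to the harmonic measure, so two slices cannot simply be composed. We will multiply and divide them by using the uniqueness in Proposition \ref{prop_boundary}. Throughout the section, $X,Y\subset\calN$ are Borel fundamental domains for the right and the left action.

\subsection{The product of slices}\label{sec_product}

\begin{defn}
Let $\mu,\mu'\in\calC$ and $\Sigma=(\calN,\mu)\times_\Gamma(\calN,\mu')$. For $\mu\otimes\mu'$-almost every $(a,b)$ we set
$$ab\coloneqq\beta_\Sigma([a,b])\in\calN .$$
The \emph{convolution} $\mu*\mu'\in\calC$ is the law of $\Sigma$.
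\end{defn}

Thus $(\gamma a\theta^{-1})(\theta b\eta)=\gamma(ab)\eta$. The measure $\mu*\mu'$ is the distribution of $ab$ in $\calN/\Gamma$, when $a$ and $b$ are chosen independently in $X$.

By uniqueness, the product defined for $(\mu,\mu')$ also serves for any pair of elements of $\calC$ which are absolutely continuous with respect to $\mu$ and $\mu'$. In particular, convolution is affine in each variable. The expressions $(ab)c$ and $a(bc)$ define equivariant maps on a triple composition, so they agree almost everywhere, and convolution is associative. Since all indices equal one, passing to the law of the opposite coupling defines an involution $\mu\mapsto\check\mu$ of $\calC$, which reverses the order of convolution.

\begin{lemma}\label{lemma_continuity}
Convolution is continuous on $\calC\times\calC$.
\end{lemma}

\begin{proof}
Suppose that $\mu_j\to\mu$ and $\mu'_j\to\mu'$. Three copies of $\Gamma$ act on $E=\calN\times\calN\times\calK$ by
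$$(a,b,z)\longmapsto(\gamma a\theta^{-1},\theta b\eta,\gamma z\eta).$$
Let $m_j$ be the image of $\mu_j\otimes\mu'_j$ under $(a,b)\mapsto(a,b,ab)$, where the product is the one of the pair $(\mu_j,\mu_j')$. Denote by $Q$ and $Q'$ the quotients of $\calN\times\calN$ and of $E$ by the last two copies of $\Gamma$.

The space $Q$ is a locally trivial bundle over $\calN/\Gamma$ with fiber $\calN/\Gamma$. In its natural trivializations, $\mu_j\otimes\mu'_j$ induces a product measure. Hence the probability measures induced on $Q$ converge to the one induced by $\mu\otimes\mu'$. Since $Q'\to Q$ is a bundle with compact fiber, the probability measures induced by $m_j$ on $Q'$ are tight.

Any of their limits comes from a measure $m$ on $E$ which is invariant under the three actions and projects to $\mu\otimes\mu'$. The quotient of $(E,m)$ by the middle copy of $\Gamma$ is a coupling. On it, $z$ and the product $ab$ of the pair $(\mu,\mu')$ are both equivariant maps to $\calK$. By Proposition \ref{prop_boundary}, $z=ab\in\calN$ almost everywhere. The projection $(a,b,z)\mapsto z\Gamma$ is continuous on the subspace $\{z\in\calN\}$ of $Q'$, and we conclude that $\mu_j*\mu_j'\to\mu*\mu'$.
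\end{proof}

\begin{lemma}\label{lemma_division}
For $\mu,\mu'\in\calC$ there is a Borel map $q:\calN\times\calN\to\calN$, right equivariant in the second variable, such that $q(a,ab)=b$ for $\mu\otimes\mu'$-almost every $(a,b)$.
\end{lemma}

\begin{proof}
Let $W=(\calN\times\calN,\mu\otimes\mu')$, and let $W'$ be $\calN\times\calN$ with the image measure under $\pi(a,b)=(a,ab)$. The map $\pi$ intertwines the actions of three copies $\Gamma_1,\Gamma_2,\Gamma_3$ of $\Gamma$, given on $W$ and $W'$ by
$$(a,b)\mapsto(\gamma a\theta^{-1},\theta b\eta),\qquad(a,z)\mapsto(\gamma a\theta^{-1},\gamma z\eta).$$
In $W'$, the sets $Y\times X$ and $X\times Y$ are fundamental domains for $\Gamma_1\times\Gamma_3$ and $\Gamma_1\times\Gamma_2$. Their preimages are fundamental domains in $W$. They have finite measure, because in $W$ these groups also have the fundamental domains $Y\times X$ and $Y\times Y$.

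Hence $\Gamma_1\backslash W$ and $\Gamma_1\backslash W'$ are $(\Gamma_2,\Gamma_3)$-couplings. Let $q$ be the lift to $W'$ of the map given by Proposition \ref{prop_boundary} for the second one, chosen to be right equivariant everywhere. Both $q\circ\pi$ and $(a,b)\mapsto b$ are equivariant maps on $\Gamma_1\backslash W$, so they coincide almost everywhere.
\end{proof}

\subsection{The absorbing measure}\label{sec_absorbing}

The next lemma turns invariance on average into invariance under almost every slice.

\begin{lemma}\label{lemma_invariance}
Let $\mu,\nu\in\calC$ satisfy $\mu*\nu=\nu*\mu=\nu$. Then, for $\mu$-almost every $a$, the map $L_a:b\mapsto ab$ is a measure preserving automorphism of $(\calN,\nu)$.
\end{lemma}

\begin{proof}
Given a bounded real Borel function $\psi$ on $\calN/\Gamma$, define for $\nu$-almost every $c$
$$\widehat\psi(c)\coloneqq\int_{\calN/\Gamma}\psi(cb)\,d\nu(b).$$
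This function is right invariant, because $(c\theta)b=c(\theta b)$ and $\nu$ is left invariant. Associativity and $\mu*\nu=\nu$ give
$$\int_X\widehat\psi(ca)\,d\mu(a)=\int_X\int_X\psi(c(ab))\,d\nu(b)\,d\mu(a)=\widehat\psi(c).$$
Using also $\nu*\mu=\nu$, we obtain
$$\int_X\int_X\big(\widehat\psi(ca)-\widehat\psi(c)\big)^2d\mu(a)\,d\nu(c)=\int_X\widehat\psi^{\,2}\,d(\nu*\mu)-\int_X\widehat\psi^{\,2}\,d\nu=0 .$$
Let $\psi$ vary in a countable family which separates measures. It follows that, for almost every $(c,a)\in X\times X$, the maps $b\mapsto c(ab)$ and $b\mapsto cb$ send $\nu$ to the same measure on $\calN/\Gamma$.

Let $q$ be given by Lemma \ref{lemma_division} for the pair $(\nu,\nu)$, so that $q(c,cb)=b$. Since $\mu*\nu=\nu$, we also have $q(c,c(ab))=ab$ for almost every $(c,a,b)$. Composing the two maps above with $q(c,\cdot)$, we see that $b\mapsto ab$ preserves $\nu$ on $\calN/\Gamma$ for almost every $a\in X$. The identity $L_{a\theta}=L_a\circ\theta$ extends this to almost every $a\in\calN$.

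Since $L_a$ is right equivariant, it also preserves $\nu$ on $\calN$. By Lemma \ref{lemma_division} for the pair $(\mu,\nu)$, it is injective on a conull set. Hence it is an automorphism.
\end{proof}

\begin{prop}\label{prop_absorbing}
There is $\nu\in\calC$ such that $\mu*\nu=\nu*\mu=\nu$ for all $\mu\in\calC$.
\end{prop}

\begin{proof}
Choose a dense sequence $(\mu_i)_{i\geq1}$ in $\calC$ and put $\mu_0=\sum_{i\geq 1}2^{-i}\mu_i$. By Theorem \ref{thm_compact}, the averages $\frac1n\sum_{l=1}^n\mu_0^{*l}$ have a limit point $\nu\in\calC$. Lemma \ref{lemma_continuity} gives $\mu_0*\nu=\nu*\mu_0=\nu$.

By Lemma \ref{lemma_invariance}, the map $L_a$ preserves $\nu$ for $\mu_0$-almost every $a$, hence for $\mu_i$-almost every $a$. Thus $\mu_i*\nu=\nu$ for all $i$. By continuity, $\mu*\nu=\nu$ for all $\mu\in\calC$. Passing to opposites, $\check\nu*\mu=\check\nu$ for all $\mu\in\calC$. In particular $\check\nu=\check\nu*\nu=\nu$, and both identities follow.
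\end{proof}

\subsection{Lattice envelopes}\label{sec_envelopes}

To prove cocompactness we use the structure theorem of Bader, Furman and Sauer \cite[Theorem A]{BFS20}, whose hypotheses are satisfied by non-elementary hyperbolic groups. Let such a group be a lattice in a locally compact second countable group. The theorem says that, up to passing to finite index subgroups and dividing by compact normal subgroups, the embedding is one of the following:
\begin{itemize}
\item[(a)] an irreducible lattice in a connected center-free semisimple Lie group without compact factors;
\item[(b)] an irreducible $S$-arithmetic lattice, up to tree extension, in the product of a non-compact Lie group and a non-compact totally disconnected group;
\item[(c)] a lattice in a totally disconnected group.
\end{itemize}

\begin{lemma}\label{lemma_envelope}
Let $\Lambda$ be a lattice in a locally compact second countable group $H$.
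\begin{itemize}
\item[(i)] If the identity component $H^\circ$ is compact and the finite subgroups of $\Lambda$ have bounded order, then $\Lambda$ is cocompact.
\item[(ii)] If $\Lambda$ is an infinite hyperbolic group with property \textup{(T)}, then it is cocompact. Moreover $H^\circ$ is compact, unless $\Lambda$ is virtually isomorphic to a lattice in $\mathrm{Sp}(n,1)$, $n\geq2$, or in $\mathrm{F}_{4(-20)}$.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), the group $H$ has a compact open subgroup $K$, which we may assume to have measure one. The covolume of $\Lambda$ is the sum of $|\Lambda\cap hKh^{-1}|^{-1}$ over the double cosets $\Lambda hK$. Hence there are finitely many of them.

For (ii), recall that a non-elementary hyperbolic group has an infinite normal subgroup of infinite index \cite{Del96}. The normal subgroup theorem \cite{Mar91} therefore excludes (b), and also (a) in higher rank. In rank one, property (T) leaves only the groups in the statement. Their non-cocompact lattices contain $\mathbb Z^2$, so they are not hyperbolic. In case (c) the group $H^\circ$ is compact, and (i) applies because finite subgroups of a hyperbolic group have bounded order.
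\end{proof}

\subsection{Proof of tautness}\label{sec_proof_taut}

\begin{proof}[Proof of Theorem \ref{thm_taut}]
Let $\nu$ be given by Proposition \ref{prop_absorbing}. Let $\calU$ be the unitary group of $\mathrm{L}^2(\calN,\nu)$, which is Polish in the strong operator topology. The left action embeds $\Gamma$ in $\calU$. The image is discrete, hence closed, since the translates of $\mathbf 1_Y$ are orthonormal.

Given $\mu\in\calC$, Lemma \ref{lemma_invariance} provides a measurable map
$$\Phi_\mu:(\calN,\mu)\to\calU,\qquad\Phi_\mu(a)\xi\coloneqq\xi\circ L_a^{-1}.$$
It satisfies $\Phi_\mu(\gamma a\eta)=\gamma\Phi_\mu(a)\eta$. By associativity,
\begin{equation}\label{eq_multiplicative}
\Phi_\mu(a)\Phi_\nu(b)=\Phi_\nu(ab)
\end{equation}
for $\mu\otimes\nu$-almost every $(a,b)$. Let $\overline\nu\in\Prob(\calU/\Gamma)$ be the image of $\nu$ under $\Phi_\nu$, and define
$$G\coloneqq\{g\in\calU\;|\;g\overline\nu=\overline\nu\}.$$
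This is a closed subgroup containing $\Gamma$. Since $L_a$ preserves $\nu$, Equation \eqref{eq_multiplicative} shows that every $\Phi_\mu$ takes values in $G$ almost everywhere.

We claim that $G$ is locally compact. Choose a compact set $K\subset\calU$ with $\overline\nu(K\Gamma/\Gamma)>1/2$. For $g\in G$, the sets $gK\Gamma$ and $K\Gamma$ must intersect, so
$$G\subset K\,\Gamma\,K^{-1}.$$
Thus $G$ is a $\sigma$-compact Polish group, and the claim follows from Baire's theorem. The $G$-invariant probability measure $\overline\nu$ is carried by $G/\Gamma$, so $\Gamma$ is a lattice in $G$. It is cocompact by Lemma \ref{lemma_envelope}.

Let $\Sigma$ be a coupling, which we normalize, and let $\mu$ be its law. Then $\Phi=\Phi_\mu\circ\beta_\Sigma$ is an equivariant map to $G$.

It remains to prove uniqueness. The image of $\nu$ under $\Phi_\nu:\calN\to G$ is the right $\Gamma$-invariant lift of $\overline\nu$, so it is a Haar measure. Regard $G$ as a coupling with this measure. Proposition \ref{prop_boundary} gives $\beta_G\circ\Phi_\nu=\mathrm{id}$ almost everywhere on $(\calN,\nu)$, and hence $\Phi_\nu\circ\beta_G=\mathrm{id}$ almost everywhere on $G$.

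Now let $\Phi_1,\Phi_2:\Sigma\to G$ be equivariant. The formulas $[\omega,g]\mapsto\beta_G(\Phi_i(\omega)g)$ define two equivariant maps from $\Sigma\times_\Gamma G$ to $\calN$, which must coincide. Applying $\Phi_\nu$, we get $\Phi_1(\omega)g=\Phi_2(\omega)g$ for almost every $(\omega,g)$. Thus $\Phi_1=\Phi_2$ almost everywhere.
\end{proof}

\begin{oss}\label{oss_compact_normal}
Every compact normal subgroup $K$ of $G$ is trivial. Indeed $G\times K$ is a coupling for the actions $\gamma(g,k)\eta=(\gamma g\eta,\eta^{-1}k\eta)$. The maps $(g,k)\mapsto g$ and $(g,k)\mapsto gk$ are both equivariant, so they agree almost everywhere.
\end{oss}

\section{Consequences of tautness}\label{sec_consequences}

We finally pass from self-couplings to couplings with an arbitrary group. The construction of the homomorphism below is due to Furman \cite{Fur99} and was put in a general form in \cite{BFS13}. We give the short argument needed here.

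\begin{proof}[Proof of Theorem \ref{thm_rigidity}]
A group is measure equivalent to its quotient by a finite normal subgroup, and any two lattices of $G$ are measure equivalent. This proves one implication, and allows us to assume that $\Gamma$ is as in Theorem \ref{thm_taut}.

Let $(\Sigma,m)$ be a $(\Gamma,\Lambda)$-coupling, with fundamental domains $X$ for $\Lambda$ and $Y$ for $\Gamma$. The quotient of $\Sigma\times\Sigma$ by the diagonal action of $\Lambda$ is a $(\Gamma,\Gamma)$-coupling. Theorem \ref{thm_taut} gives a $\Lambda$-invariant map $\Phi:\Sigma\times\Sigma\to G$ such that
$$\Phi(\gamma\omega,\gamma'\omega')=\gamma\,\Phi(\omega,\omega')\,\gamma'^{-1}.$$
The quotient of $\Sigma^3$ by $\Lambda$ and by the middle copy of $\Gamma$ is also a $(\Gamma,\Gamma)$-coupling. Uniqueness on this coupling gives
$$\Phi(\omega,\omega')\Phi(\omega',\omega'')=\Phi(\omega,\omega'')$$
almost everywhere. Fix a generic $\omega''$ and put $\Psi(\omega)\coloneqq\Phi(\omega,\omega'')$, so that $\Phi(\omega,\omega')=\Psi(\omega)\Psi(\omega')^{-1}$. The $\Lambda$-invariance of $\Phi$ shows that $\rho(\lambda)\coloneqq\Psi(\omega)^{-1}\Psi(\omega\lambda)$ is essentially independent of $\omega$. Thus $\rho:\Lambda\to G$ is a homomorphism and
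$$\Psi(\gamma\omega\lambda)=\gamma\,\Psi(\omega)\,\rho(\lambda).$$

For a compact set $K\subset G$ we have $m(\Psi^{-1}(K))\leq|\Gamma\cap KK^{-1}|\,m(Y)<\infty$. Choose $K$ such that $A=X\cap\Psi^{-1}(K)$ has positive measure. If $V\subset G$ is compact, the sets $A\lambda$ with $\rho(\lambda)\in V$ are disjoint and contained in $\Psi^{-1}(KV)$, so there are finitely many of them. Hence $\rho$ has finite kernel and discrete image.

The map $\Psi$ sends the finite measure on $\Sigma/\Lambda$ to a $\Gamma$-invariant measure $p$ on $G/\rho(\Lambda)$. The measure $\int_{G/\Gamma}gp\,dg$ is then finite and $G$-invariant, so $\rho(\Lambda)$ is a lattice.

(i) Property (T) passes from $\Gamma$ to $G$ and then to $\rho(\Lambda)$. If $\Lambda$ is hyperbolic, Lemma \ref{lemma_envelope}(ii) shows that $\rho(\Lambda)$ is cocompact. Hence $\Gamma$ and $\Lambda$ are both quasi-isometric to $G$.

(ii) By Lemma \ref{lemma_envelope}(ii) and Remark \ref{oss_compact_normal}, the group $G$ is totally disconnected. By Lemma \ref{lemma_envelope}(i), the lattice $\rho(\Lambda)$ is cocompact. Since $G$ is compactly generated, it acts properly and vertex transitively on a connected locally finite graph, namely a Cayley--Abels graph. Both $\Gamma$ and $\Lambda$ act properly and cocompactly on it.

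(iii) As $\Gamma$ is cocompact, left translations define a homomorphism from $G$ to the quasi-isometry group of $\Gamma$. Its kernel acts trivially on the boundary. The kernel of the boundary action of a non-elementary hyperbolic locally compact group is compact \cite{CCMT15}, so the homomorphism is injective by Remark \ref{oss_compact_normal}. Thus $G$ is countable, hence discrete, and both $\Gamma$ and $\rho(\Lambda)$ have finite index in it.
\end{proof}

Recall that a random group in the triangular model at density $d$ has $n$ generators and $\lfloor(2n-1)^{3d}\rfloor$ random cyclically reduced relators of length three, where $n$ tends to infinity.

\begin{proof}[Proof of Corollary \ref{cor_random}]
For $1/3<d<1/2$, with probability tending to one, the group $\Gamma$ is infinite, torsion-free and hyperbolic, has cohomological dimension two and has property (T) \cite{Zuk03,Oll05,KK13}. It is then not virtually isomorphic to a lattice in $\mathrm{Sp}(n,1)$ or $\mathrm{F}_{4(-20)}$, since such lattices have larger virtual cohomological dimension. The first assertion follows from Theorem \ref{thm_rigidity}(ii).

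By Theorem \ref{thm_rigidity}(i), all the infinite hyperbolic groups with property (T) which are measure equivalent to a fixed $\Lambda$ are quasi-isometric to one another. Their boundaries therefore have the same finite conformal dimension. On the other hand, the conformal dimension of $\partial\Gamma$ tends to infinity in probability \cite{DM19}. This proves the second assertion.
\end{proof}

\begin{oss}
We do not determine whether $G$ is discrete for a random group. By Theorem \ref{thm_rigidity}, discreteness would imply that every countable group measure equivalent to a random group is virtually isomorphic to it. What remains is a question on automorphism groups of locally finite graphs with a proper cocompact action of $\Gamma$, and it no longer involves measure theory.
\end{oss}

\end{document}
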